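\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage[mathscr]{euscript}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{reminder}[theorem]{Reminder}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\be}{\begin{enumerate}[\upshape (i)]}
\newcommand{\ee}{\end{enumerate}}
\newcommand{\la}{\longrightarrow}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\uK}{\underline{\mathbb{K}}}
\newcommand{\wK}{\widetilde{\mathbb{K}}}
\newcommand{\A}{\mathbf{Ac}}
\newcommand{\ca}{\mathscr{A}}
\newcommand{\cc}{\mathscr{C}}
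\newcommand{\cd}{\mathscr{D}}
\newcommand{\ce}{\mathscr{E}}
\newcommand{\cg}{\mathscr{G}}
\newcommand{\ch}{\mathscr{H}}
\newcommand{\cl}{\mathscr{L}}
\newcommand{\cn}{\mathscr{N}}
\newcommand{\cp}{\mathscr{P}}
\newcommand{\cq}{\mathscr{Q}}
\newcommand{\cs}{\mathscr{S}}
\newcommand{\ct}{\mathscr{T}}
\newcommand{\cv}{\mathscr{V}}
\newcommand{\cx}{\mathscr{X}}
\newcommand{\op}{^{\mathrm{op}}}
\newcommand{\ov}{\overline}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Mot}{Mot}
\DeclareMathOperator{\Sep}{Sep}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}
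\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{A realization theorem for the $K$-theory of abelian categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Schlichting proved that $\KK_{-1}$ of an abelian category is zero, and
Neeman showed that $\KK_{-2}$ need not be. We prove that the vanishing of
$\KK_{-1}$ is the only restriction on the $K$-groups. Over an algebraically
closed field $k$, every $\KK(k)$-module spectrum with $\pi_{-1}=0$ is the
$K$-theory of an abelian category, and even of a simple von Neumann regular
algebra.

Over other fields this statement can fail. We find the correct one for
every perfect field.
\end{abstract}

\maketitle

\tableofcontents

\setcounter{section}{-1}

\section{Introduction}
\label{S0}

Let $\ca$ be a small abelian category, and let $\KK(\ca)$ be its
nonconnective $K$-theory spectrum. Schlichting~\cite{Schlichting06} proved
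that $\KK_{-1}(\ca)=0$, and conjectured the vanishing of all the negative
$K$-groups. Antieau, Gepner and Heller~\cite{AGH19} extended both the theorem
and the conjecture to categories with a bounded $t$-structure.
Neeman~\cite{Neeman21} refuted the conjectures, by an example with
$\KK_{-2}(\ca)\neq0$. In this article we prove a converse to Schlichting's
theorem. Given any field $k$, and any abelian groups $\{G_n\}_{n\in\zz}$
with $G_{-1}=0$, Corollary~\ref{C6.3} produces a $k$-linear abelian category
$\ca$ such that
\[
\KK_n(\ca)\cong G_n\qquad\text{for all }n\in\zz .
\]
Moreover every short exact sequence in $\ca$ splits. It is the category of
finitely generated projective modules over a simple von Neumann regular
$k$-algebra.

We can also prescribe the spectrum. If $\ca$ is $k$-linear then $\KK(\ca)$ is
a module over $\KK(k)$. Corollary~\ref{C6.2} says that, for $k$ algebraically
closed, \emph{a $\KK(k)$-module $X$ is the $K$-theory of a $k$-linear abelian
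category if and only if $\pi_{-1}X=0$.} For $k=\qq(t)$ this is false, see
Example~\ref{E6.5}. The reason is that $\KK_{-1}(\ca\otimes S)$ has to vanish
for every separable $k$-algebra $S$. Our main result, Theorem~\ref{T6.1},
shows that over a perfect field nothing else goes wrong. It considers the
spectra $\KK(\ca\otimes S)$ for all $S$ at once, together with the operations
linking them, and says that such a system is realized exactly when all of its
groups $\pi_{-1}$ vanish. We do not classify the module spectra arising over
an imperfect field, or over $\zz$.

Since Neeman's article, Ramzi, Sosnilo and Winges~\cite{RSW24,RSW25} have
proved that every spectrum is the $K$-theory of a stable $\infty$-category.
By combining this with Neeman's construction they disproved the nonconnective
theorem of the heart. Efimov~\cite{Efimov26} proved the theorem of the heart
for homotopy $K$-theory, and found the exact range in which it holds for
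$\KK$. His Theorem~7.1, which shows the range to be sharp, gives further
abelian categories and bounded $t$-structures with nonzero negative
$K$-groups. These results do not prescribe the $K$-theory of an abelian
category. For simple von Neumann regular rings, Ara, Goodearl and
Pardo~\cite{AGP02} realized every countable abelian group as $K_0$. We know
of no earlier example of a von Neumann regular ring with a nonzero negative
$K$-group. Such rings are regular coherent, so our examples also show that the
hypotheses on polynomial extensions cannot be dropped from the vanishing
theorem of Bartels and L\"uck~\cite[Theorem~11.1]{BartelsLueck20}.

The proof has two halves. In Sections~\ref{S2} and~\ref{S3} we show how to
modify a category with a bounded $t$-structure while keeping control of its
$K$-theory. The outcome is Theorem~\ref{T3.3}: over any field, such a category
has the $K$-theory of a simple von Neumann regular algebra. In
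Sections~\ref{S4} and~\ref{S5} we apply Neeman's category of acyclic complexes
to a suitable Krull--Schmidt category. This gives a bounded $t$-structure
with the desired $K$-theory plus an explicit extra summand. The extra summand
is removed in Section~\ref{S6}.

\section{Separable motives}
\label{S1}

\begin{notation}
\label{N1.1}
We fix a field $k$, and unadorned tensor products are over $k$. A \emph{stable
category} will mean a small, idempotent-complete, $k$-linear stable
$\infty$-category. When convenient we present it as a pretriangulated dg
category. Functors between stable categories are exact and $k$-linear. We
write $\RHom(x,y)$ for the complex of maps, graded cohomologically, and
$\Hom(x,y)$ for its $H^0$. The coproduct $\bigoplus_i\cc_i$ consists of the
families of objects almost all of which are zero. A sequence
$\cc'\to\cc\to\cc''$ is \emph{exact} if the first functor is fully faithful
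and $\cc''$ is the idempotent completion of the Verdier quotient. A
\emph{$t$-category} is a stable category with a bounded $t$-structure.

If $B$ is a dg algebra or a small dg category, we often write $B$ for the
stable category $\Perf(B)$, as in $\cc\otimes B$ or $\KK(B)$. Similarly an
abelian category $\ca$ stands for $\mathbf{D}^b(\ca)$. If $B$ is an algebra, a
\emph{$B$-object} of $\cc$ is a functor $\Perf(B)\to\cc$, which we denote by
its value on $B$. An algebra is \emph{separable} if it is finite-dimensional
and is semisimple after every extension of the ground field. Tensor products
of separable algebras are separable. If $k$ is perfect then every
finite-dimensional semisimple algebra is separable.
\end{notation}

\begin{reminder}
\label{R1.2}
Let $U$ be the universal localizing invariant of $k$-linear stable categories,
with values in the presentable stable $\infty$-category $\Mot(k)$. We need
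the following facts, see \cite{BGT13}, \cite{CT12} and
\cite[Section~5]{HSS17}.
\be
\item
The functor $U$ is symmetric monoidal. It preserves filtered colimits, takes
exact sequences to cofiber sequences, and takes semiorthogonal decompositions
to direct sums.
\item
If $S$ is a separable algebra then $U(S)$ is compact, and
\[
\map\big(U(S),U(\cc)\big)\simeq\KK(\cc\otimes S\op).
\]
The objects of $\cc\otimes S\op$ are the $S$-objects of $\cc$, and the class
$[A]$ of an $S$-object corresponds to the map $U(S)\to U(\cc)$ that it
induces.
\ee
\end{reminder}

\begin{defin}
\label{D1.3}
Let $\Sep(k)\subset\Mot(k)$ be the localizing subcategory generated by the
$U(S)$ with $S$ separable. Its objects will be called \emph{separable
motives}. For $M\in\Sep(k)$ we put $M(S)=\map(U(S),M)$. We define
$\uK(\cc)\in\Sep(k)$ to be the image of $U(\cc)$ under the right adjoint of the
inclusion, so that
\[
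\uK(\cc)(S)\simeq\KK(\cc\otimes S\op).
\]
\end{defin}

\begin{remark}
\label{R1.4}
The motives $U(S)$ were studied by Tabuada and Van den Bergh~\cite{TVdB16}.
They are compact generators of $\Sep(k)$. Hence the functors $M\mapsto M(S)$
detect equivalences, and $\uK$ preserves filtered colimits and takes exact
sequences to cofiber sequences. The subcategory $\Sep(k)$ is closed under
tensor products.

By Morita theory~\cite{SS03}, a separable motive is the same as a family of
spectra $M(S)$ with a coherent action of the spectra $\KK(S'\otimes S\op)$. If
$k$ is algebraically closed then every separable algebra is a product of
matrix algebras. In that case $M\mapsto M(k)$ is an equivalence from $\Sep(k)$
to the category of $\KK(k)$-modules, and $\uK$ is just $\KK$.
\end{remark}

\begin{reminder}
\label{R1.5}
Let $\cc$ be a $t$-category. Following Burklund and Levy~\cite{BL23}, a functor
$f:\cc\to\cn$ to a stable category is \emph{unipotent} if its image generates
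$\cn$ as a thick subcategory, and
$\Hom(A,\Sigma^iB)\to\Hom(fA,\Sigma^ifB)$ is bijective for
$A,B\in\cc^\heartsuit$ and $i\leq0$. We will use two theorems.
\be
\item
We have $\KK_{-1}(\cc)=0$. If $\cc^\heartsuit$ is noetherian then
$\KK_j(\cc)=0$ for all $j<0$. See \cite[Theorems~1.1 and~1.2]{AGH19}.
\item
If $f:\cc\to\cn$ is unipotent then $\cn$ has a bounded $t$-structure, whose
heart is noetherian if $\cc^\heartsuit$ is, and $\KK_j(f)$ is an isomorphism
for $j\geq0$. See \cite[Theorem~1.3 and Section~3.3]{BL23}.
\ee
It follows that, for unipotent $f$, the map $\KK_j(f)$ is an isomorphism for
$j\geq-1$, and for all $j$ if $\cc^\heartsuit$ is noetherian.
\end{reminder}

\begin{lemma}
\label{L1.6}
\be
\item
If $\cc$ is a $t$-category and $S$ is separable, then $\cc\otimes S\op$ is a
$t$-category. Its heart consists of the $S$-objects lying in $\cc^\heartsuit$.
\item
Let $\cv=\bigoplus_i\Perf(S_i)$ with each $S_i$ separable. A unipotent functor
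$f:\cv\to\cn$ induces an equivalence $U(\cv)\to\uK(\cn)$.
\ee
\end{lemma}

\begin{proof}
The category $\cc\otimes S\op$ consists of the compact $S$-modules in
$\Ind\cc$. By separability every module $Y$ is a summand of the free module
$S\otimes Y$, so a module is compact if and only if its underlying object is
in $\cc$. Since $S\otimes-$ is $t$-exact, the truncation functors lift to
modules. This proves (i).

Every object in the heart of $\cv\otimes S\op$ is a summand of the free module
on an object of $\cv^\heartsuit$. Passing to free modules tensors each $\RHom$
with $S$. Hence $f\otimes S\op$ is unipotent. The heart of its source is
noetherian, so it induces an equivalence on $\KK$. This holds for every $S$,
proving (ii).
\end{proof}

\section{The $t$-structure on a quotient by bricks}
\label{S2}

The quotient of a $t$-category by the thick subcategory generated by a Serre
subcategory of the heart has a bounded $t$-structure. We need a variant, in
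which the objects being killed may have many subobjects.

\begin{lemma}
\label{L2.1}
Let $\cg$ be a $t$-category, and let $\{N_j\}_{j\in J}$ be objects of
$\cg^\heartsuit$. Assume that
\be
\item
each $D_j=\End(N_j)$ is a separable division algebra, and $\Hom(N_i,N_j)=0$
for $i\neq j$;
\item
there is a function $d$, from the objects of $\cg^\heartsuit$ to the
non-negative integers, such that $d(\Coker f)<d(M)$ for every nonzero map
$f:N_j\to M$ in $\cg^\heartsuit$.
\ee
Let $\cn$ be the thick subcategory generated by the $N_j$, let
$q:\cg\to\cq=\cg/\cn$ be the Verdier quotient, and put
\[
\ch=\{M\in\cg^\heartsuit\mid\Hom(N_j,M)=0\text{ for all }j\}.
\]
Then $\cq$ is a $t$-category whose heart contains $q(\ch)$, and $q$ is faithful
on the ordinary category $\ch$. There is a cofiber sequence
\[
\bigoplus_{j\in J}U(D_j)\xrightarrow{\ [N_j]\ }\uK(\cg)\la\uK(\cq).
\]
\end{lemma}

\begin{proof}
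We begin by showing that, for $M,M'\in\ch$, the map
\begin{equation}
\label{E2.1}
\Hom(M,\Sigma^rM')\la\Hom(qM,\Sigma^rqM')
\end{equation}
is bijective for $r<0$ and injective for $r=0$. Put $Z_0=M'$, and inductively
form triangles $W_m\to Z_m\to Z_{m+1}$ in $\Ind\cg$, where
\[
W_m=\bigoplus_{j}\RHom(N_j,Z_m)\otimes_{D_j}N_j
\]
and $W_m\to Z_m$ is evaluation. The map $\RHom(N_i,W_m)\to\RHom(N_i,Z_m)$ is
surjective on cohomology. Therefore $Z=\colim Z_m$ is right orthogonal to
$\cn$. The cone of $M'\to Z$ is in $\Ind\cn$, and hence
$\RHom(qM,qM')\simeq\RHom(M,Z)$.

We claim that all the complexes $\RHom(N_i,Z_m)$ have cohomology only in
degrees $\geq1$. For $m=0$ this holds because $M'\in\ch$. If it holds for $m$,
then $W_m$ is a coproduct of objects $\Sigma^{-s}N_j$ with $s\geq1$. Thus
$\RHom(N_i,W_m)$ has cohomology only in degrees $\geq1$, and by (i) its $H^1$
maps isomorphically to $H^1\RHom(N_i,Z_m)$. The long exact sequence, with the
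surjectivity noted above, gives the claim for $m+1$. It follows that
$\RHom(M,W_m)$ has cohomology only in degrees $\geq1$, for every $m$. So the
maps $\Hom(M,\Sigma^rZ_m)\to\Hom(M,\Sigma^rZ_{m+1})$ are bijective for $r<0$ and
injective for $r=0$. This proves the assertion about \eqref{E2.1}.

Let $\cx$ be the extension closure of $q(\ch)$ in $\cq$. Let $\cq^{\leq0}$ be
the extension closure of $\bigcup_{r\geq0}\Sigma^r\cx$, and let $\cq^{\geq0}$ be
the extension closure of $\bigcup_{r\leq0}\Sigma^r\cx$. By the above,
$\Hom(\cq^{\leq-1},\cq^{\geq0})=0$. To produce truncation triangles we write
$*$ for the usual associative operation of forming extensions, and prove that
\begin{equation}
\label{E2.2}
qM\in(\Sigma\cx)*\cx\qquad\text{for all }M\in\cg^\heartsuit.
\end{equation}
We use induction on $d(M)$. If $M\in\ch$ there is nothing to prove. Otherwise
choose a nonzero $f:N_j\to M$. Its kernel is a proper subobject of $N_j$, and
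lies in $\ch$ by (i). We have $qM\cong q\Cone(f)$, and there is a triangle
\[
\Sigma\Ker f\la\Cone(f)\la\Coker f .
\]
By (ii) the induction applies to $\Coker f$. Hence
$qM\in(\Sigma\cx)*(\Sigma\cx)*\cx=(\Sigma\cx)*\cx$.

From \eqref{E2.2} and the boundedness of the $t$-structure on $\cg$ we obtain
$q(\cg^{\leq-1})\subset\cq^{\leq-1}$ and $q(\cg^{\geq1})\subset\cq^{\geq0}$. Every
object of $\cg$ lies in $\cg^{\leq-1}*\cg^\heartsuit*\cg^{\geq1}$. Its image
therefore lies in
\[
\cq^{\leq-1}*(\Sigma\cx)*\cx*\cq^{\geq0}\ \subset\ \cq^{\leq-1}*\cq^{\geq0}.
\]
Thus $(\cq^{\leq0},\cq^{\geq0})$ is a $t$-structure. It is bounded by
\eqref{E2.2}, and its heart contains $q(\ch)$. A triangulated category with a
bounded $t$-structure is idempotent-complete~\cite{LeChen07}, so $\cq$ is a
$t$-category.

Finally, the $N_j$ define a functor $\bigoplus_j\Perf(D_j)\to\cn$, which is
unipotent by (i). The cofiber sequence comes from Lemma~\ref{L1.6}(ii) and the
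exact sequence $\cn\to\cg\to\cq$.
\end{proof}

\begin{construction}
\label{C2.2}
Let $\cc$ be a $t$-category. For each $i$ in a set $I$, suppose we are given a
separable division algebra $D_i$ and a $D_i$-object $E_i$ lying in
$\cc^{\leq0}$. These define a right $t$-exact functor
\[
\phi:\cv=\bigoplus_{i\in I}\Perf(D_i)\la\cc .
\]
Let $\cg$ be the stable category of triples $(V,Y,u)$ with $V\in\cv$,
$Y\in\cc$ and $u:\phi V\to Y$. The complex of maps from $(V,Y,u)$ to
$(V',Y',u')$ is the fiber of
\begin{equation}
\label{E2.3}
\RHom(V,V')\oplus\RHom(Y,Y')\la\RHom(\phi V,Y').
\end{equation}
There is a semiorthogonal decomposition of $\cg$ into $\cv$ and $\cc$, so the
two projections give $U(\cg)\simeq U(\cv)\oplus U(\cc)$. We write
$\iota Y=(0,Y,0)$ and $L_i=(D_i,0,0)$.

Declare $(V,Y,u)$ to be in $\cg^{\leq0}$, respectively $\cg^{\geq0}$, if both $V$
and $Y$ satisfy the corresponding condition. This is a bounded $t$-structure.
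The orthogonality follows from \eqref{E2.3}. Truncations exist because the
composite $\phi(\tau^{\leq0}V)\to\phi V\to Y$ lifts to $\tau^{\leq0}Y$. For
$M=(V,Y,u)\in\cg^\heartsuit$ we put $d(M)=\dim_kV$.

Now suppose that $B\to E_i\xrightarrow{p}A$ is a triangle of $D_i$-objects, with
$A\in\cc^\heartsuit$ and $B\in\cc^{\leq0}$. We define
\[
N(p)=(D_i,A,p)\in\cg^\heartsuit .
\]
For $M=(V,Y,u)\in\cg^\heartsuit$, formula \eqref{E2.3} identifies
$\RHom(N(p),M)$ with the fiber of $\RHom(D_i,V)\to\RHom(B,Y)$. Both of these
complexes have cohomology only in degrees $\geq0$, and hence
\begin{equation}
\label{E2.4}
\Hom\big(N(p),M\big)=\Ker\big(\Hom(D_i,V)\la\Hom(B,Y)\big).
\end{equation}
The map on the right takes $v$ to the restriction of $u\circ\phi(v)$ to $B$.
We record the consequences.
\be
\item
$\End(N(p))=D_i$. Indeed, it embeds in $D_i$ by \eqref{E2.4}, and $D_i$ acts on
$N(p)$.
\item
There are no nonzero maps from $N(p)$ to $\iota Y$ with $Y\in\cc^\heartsuit$, nor
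to an object $N(p')$ belonging to a different index $i'$.
\item
A nonzero map $f:N(p)\to M$ is nonzero on the first component. Therefore
$d(\Coker f)<d(M)$.
\item
If $E_i=A\oplus B$ with $B\neq0$, and $p,p'$ are the projections to $A$ and $B$,
then $\Hom(N(p),N(p'))=\Ker(D_i\to\End(B))=0$.
\item
Let $s_i:\Sigma^{-1}L_i\to\iota E_i$ be the map whose cone is $(D_i,E_i,\id)$.
Then $N(p)$ is the cone of $\iota(p)\circ s_i$.
\ee
\end{construction}

\begin{remark}
\label{R2.3}
By (v), killing $N(p)$ adjoins a section of $p$. Universal constructions of
this kind go back to Bergman~\cite{Bergman74}. The study of their $K$-theory
by means of a category like $\cg$ goes back to
Waldhausen~\cite{Waldhausen78}; see also \cite{BL23} and \cite{LT23}.
Lemma~\ref{L2.1} lets us perform them without losing the bounded
$t$-structure, so that they can be repeated. All the d\'evissage takes place
in $\cn$, whose heart is noetherian, which is why we control the $K$-groups in
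every degree.
\end{remark}

\section{The passage to von Neumann regular algebras}
\label{S3}

We apply Construction~\ref{C2.2} twice. The first application will be needed
in Section~\ref{S6}.

\begin{lemma}
\label{L3.1}
Let $\cc$ be a nonzero $t$-category and let $\{D_i\}_{i\in I}$ be separable
division algebras. The cofiber of any map $\bigoplus_iU(D_i)\to\uK(\cc)$ is
equivalent to $\uK(\cc')$ for some nonzero $t$-category $\cc'$.
\end{lemma}

\begin{proof}
The $i$th component of the map is an element of $K_0(\cc\otimes D_i\op)$. By
Lemma~\ref{L1.6}(i) it can be written as $[A_i]-[B_i]$, with $A_i$ and $B_i$ two
$D_i$-objects in $\cc^\heartsuit$. Adding a common nonzero summand, we may assume
that both are nonzero. Apply Construction~\ref{C2.2} to $E_i=A_i\oplus B_i$, and
let $p_i,p_i'$ be the two projections. By Construction~\ref{C2.2}(i)--(iv),
the family of all the $N(p_i)$ and $N(p_i')$ satisfies the hypotheses of
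Lemma~\ref{L2.1}, and $\iota(\cc^\heartsuit)\subset\ch$. Let $\cc'$ be the
quotient. It is nonzero because $q$ is faithful on $\ch$. Its $\uK$ is the
cofiber of
\[
U(\cv)\oplus U(\cv)
\xrightarrow{\ \left(\begin{smallmatrix}1&1\\ {[A]}&{[B]}\end{smallmatrix}\right)\ }
U(\cv)\oplus\uK(\cc),
\]
which is the cofiber of $[A]-[B]:U(\cv)\to\uK(\cc)$.
\end{proof}

\begin{lemma}
\label{L3.2}
For every $t$-category $\cc$ there is a $t$-category $\cc'$ and a $t$-exact
functor $g:\cc\to\cc'$ such that
\be
\item
$g$ is faithful on hearts, and $\uK(g)$ is an equivalence;
\item
$g(\xi)=0$ for every $\xi:A\to\Sigma^nB$ with $A,B\in\cc^\heartsuit$ and $n\geq1$;
\item
if $A,B\in\cc^\heartsuit$ and $B\neq0$, there is a monomorphism $gA\to gB$ in the
heart of $\cc'$.
\ee
\end{lemma}

\begin{proof}
Let $I$ be the set of all the quadruples $i=(A,B,n,\xi)$ as in (ii). For each
of them put $D_i=k$, and choose a triangle
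\[
\Sigma^{n-1}B\la E_i\xrightarrow{\ p_i\ }A\xrightarrow{\ \xi\ }\Sigma^nB .
\]
Apply Construction~\ref{C2.2}, and then apply Lemma~\ref{L2.1} to the family
$\{N(p_i)\}_{i\in I}$. Let $\cc'$ be the quotient and put $g=q\iota$. Since
$\iota(\cc^\heartsuit)\subset\ch$, the functor $g$ is $t$-exact and is faithful on
hearts. Furthermore $\uK(\cc')$ is the cofiber of a map
$U(\cv)\to U(\cv)\oplus\uK(\cc)$ whose first component is the identity. This
proves (i).

By Construction~\ref{C2.2}(v), the map
$g(p_i)\circ q(s_i):\Sigma^{-1}qL_i\to gA$ is an isomorphism. Thus $g(p_i)$ is
split epi. As $\xi\circ p_i=0$ we deduce (ii).

For (iii) take $i=(A,B,1,0)$, so that $E_i=A\oplus B$, and let $p'$ be the
projection to $B$. By Construction~\ref{C2.2}(ii) and (iv) the object $N(p')$
is in $\ch$. By Construction~\ref{C2.2}(v) there is a triangle
\[
gA\cong\Sigma^{-1}qL_i\la gB\la qN(p').
\]
All three terms are in the heart, so this is a short exact sequence.
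\end{proof}

Recall that a ring $R$ is \emph{von Neumann regular} if $f\in fRf$ for every
$f\in R$. The finitely generated projective modules over such a ring form an
abelian category, whose bounded derived category is $\Perf(R)$.

\begin{theorem}
\label{T3.3}
Let $k$ be any field and let $\cc$ be a nonzero $t$-category over $k$. There
is a simple, unital, von Neumann regular $k$-algebra $R$, and a $t$-exact
functor $\cc\to\Perf(R)$ inducing an equivalence $\uK(\cc)\to\uK(R)$. In
particular $\KK(\cc)\simeq\KK(R)$.
\end{theorem}

\begin{proof}
Iterating Lemma~\ref{L3.2} gives a sequence of $t$-exact functors
$\cc=\cc_0\to\cc_1\to\cc_2\to\cdots$. The colimit $\cc_\infty$ is a $t$-category
with heart $\ca=\colim\cc_m^\heartsuit$. By Lemma~\ref{L3.2}(i) we have $\ca\neq0$
and $\uK(\cc)\simeq\uK(\cc_\infty)$. By Lemma~\ref{L3.2}(ii) we have
$\Hom(A,\Sigma^nB)=0$ for $A,B\in\ca$ and $n\neq0$. In particular all short exact
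sequences in $\ca$ split. Now Lemma~\ref{L3.2}(iii) says that every object of
$\ca$ is a direct summand of every nonzero object.

Choose a nonzero $G\in\ca$ and put $R=\End(G)$. The object $G$ generates
$\cc_\infty$ as a thick subcategory, and $\RHom(G,G)\simeq R$. Hence
$\cc_\infty\simeq\Perf(R)$, and $\ca$ is the category of finitely generated
projective modules. Let $f\in R$. The maps $G\to\Ima f\to G$ are split epi and
split mono respectively, so $f\in fRf$. If $f\neq0$ then $G$ is a summand of
$\Ima f$, so $1=afb$ for some $a,b\in R$. Therefore $R$ is simple.
\end{proof}

\begin{remark}
\label{R3.4}
Applied to the example of \cite{Neeman21}, Theorem~\ref{T3.3} already yields a
von Neumann regular ring with $\KK_{-2}(R)\neq0$.
\end{remark}

\section{Krull--Schmidt categories with a prescribed motive}
\label{S4}

\begin{defin}
\label{D4.1}
A stable category $\ct$ will be called \emph{semiprimary} if, for every
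$t\in\ct$, the algebra $\End(t)$ has a nilpotent ideal of finite codimension.
\end{defin}

In a semiprimary category every object is a finite direct sum of
indecomposables. For indecomposable $t$ the algebra $\End(t)$ is local, and its
residue algebra $D_t$ is a finite-dimensional division algebra.

The next lemma writes an arbitrary category as a localization of a directed
one. For earlier uses of this device see Neeman, Ranicki and
Schofield~\cite{NRS04} and Efimov~\cite{Efimov25}.

\begin{lemma}
\label{L4.2}
For every stable category $\cd$ there is a semiprimary stable category $\ct$
with
\[
U(\ct)\simeq F\oplus\Sigma^{-1}U(\cd),
\]
where $F$ is a nonempty coproduct of copies of $U(k)$.
\end{lemma}

\begin{proof}
Let $\cd_0\subset\cd$ be the full dg subcategory of the objects
$z\oplus\Sigma z$. It generates $\cd$ as a thick subcategory, and its objects
vanish in $K_0(\cd)$. Let $\Lambda$ be the dg category whose objects are the
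pairs $(x,i)$, with $x\in\cd_0$ and $i\geq0$ an integer, and with
\[
\Lambda\big((x,i),(y,j)\big)=
\begin{cases}
\cd_0(x,y)&\text{if }i<j,\\
k&\text{if }(x,i)=(y,j),\\
0&\text{otherwise.}
\end{cases}
\]
Put $\cl=\Perf(\Lambda)$, and let $\ct\subset\cl$ be the thick subcategory
generated by the cones of the maps $(x,i)\to(x,i+1)$ given by $\id_x$. The
obvious functor $\cl\to\cd$ kills $\ct$. The ind-object $Z=\colim_m(y,m)$
satisfies $\RHom((x,i),Z)\simeq\cd_0(x,y)$, so it is right orthogonal to $\ct$.
The cone of $(y,j)\to Z$ lies in $\Ind\ct$. Hence the complex of maps from
$(x,i)$ to $(y,j)$ in $\cl/\ct$ is $\cd_0(x,y)$, and the sequence
$\ct\to\cl\to\cd$ is exact.

The objects with second coordinate $i$ generate a subcategory
$\cl_i\simeq\bigoplus_x\Perf(k)$, and the $\cl_i$ form a semiorthogonal
decomposition of $\cl$. Therefore $F=U(\cl)$ is the coproduct of one copy of
$U(k)$ for each object of $\Lambda$. The map $F\to U(\cd)$ has components
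$[x]=0$, so it is null. This gives the formula for $U(\ct)$.

Each $t\in\cl$ lies in the subcategory generated by $\cl_0,\dots,\cl_m$ for some
$m$, and there it has a functorial filtration with subquotients $t_i\in\cl_i$.
The algebra $\prod_i\End(t_i)$ is finite-dimensional. It remains to see that
the kernel of $\End(t)\to\prod_i\End(t_i)$ is nilpotent. Suppose that
$a\to t\to b$ is a functorial triangle, that $f\in\End(t)$ induces zero on $b$,
and that $f'\in\End(t)$ induces zero on $a$. Then $f$ factors through $a\to t$,
and hence $f'f=0$. By induction on $m$, the $(m+1)$st power of the kernel
vanishes.
\end{proof}

The following is a special case of the $k$-linear form of the theorem of
Ramzi, Sosnilo and Winges, see \cite[Appendix~B]{RSW25}. As this case has a
short proof we include it. The cone construction is theirs.

\begin{lemma}
\label{L4.3}
Every separable motive is equivalent to $U(\cd)$ for some stable category
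$\cd$.
\end{lemma}

\begin{proof}
We make three observations. First, for any functor $f:\ce\to\cd$ there is a
functor $\cd\to\Cone(f)$ exhibiting $U(\Cone(f))$ as the cofiber of $U(f)$. To
see this, let $\ce^+$ be the category of $\aleph_1$-compact objects in
$\Ind\ce$. It has countable coproducts, so $U(\ce^+)=0$ by the Eilenberg
swindle. Let $\Cone(f)$ be the pushout of $\ce^+\leftarrow\ce\to\cd$. A pushout
of a fully faithful functor is fully faithful, with the same quotient
\cite[Section~2]{RSW25}. Hence $U$ preserves this pushout.

Second, let $\cv=\bigoplus_j\Perf(S_j)$ with the $S_j$ separable. Then every map
$U(\cv)\to U(\ce)$ is induced by a functor. This is by
Reminder~\ref{R1.2}(ii), since every element in $K_0$ of a stable category is
the class of an object.

Third, for each $n\in\zz$ there is a stable category $\cs^n$ with
$U(\cs^n)\simeq\Sigma^nU(k)$. For $\cs^1$ take the cone of $\Perf(k)\to0$. For
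$\cs^{-1}$ apply Lemma~\ref{L4.2} to $\Perf(k)$, realize the inclusion
$F\to U(\ct)$ by a functor, and take the cone. The others are tensor powers.

Now let $\alpha:U(\cv)\otimes U(\cs^n)\to U(\cd)$ be any map, with $\cv$ as above.
By the second observation there is a functor
$\Perf(k)\to\cs^{-n}\otimes\cs^n$ inducing an equivalence of motives. It gives
a functor $e:\cd\to\cd\otimes\cs^{-n}\otimes\cs^n$ with the same property. As
$U(\cs^n)$ is invertible, the map $U(e)\circ\alpha$ is of the form
$\beta\otimes\id$, with $\beta:U(\cv)\to U(\cd\otimes\cs^{-n})$. We have
$\beta=U(f)$ for some functor $f$. Composing $e$ with the functor to
$\Cone(f\otimes\cs^n)$, we obtain a functor $\cd\to\cd'$ which exhibits
$U(\cd')$ as the cofiber of $\alpha$.

Let $M$ be a separable motive. Choose a sequence of integers $n_0,n_1,\dots$ in
which every integer occurs infinitely often. We construct functors
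$0=\cd_0\to\cd_1\to\cdots$, with each $U(\cd_m)$ separable, and compatible maps
$U(\cd_m)\to M$. Given the $m$th map, let $Y_m$ be its fiber. Choose $\cv$ and a
map $\Sigma^{n_m}U(\cv)\to Y_m$ whose image in $\pi_{n_m}Y_m(S)$ is everything, for
every separable $S$. Let $\cd_m\to\cd_{m+1}$ realize the cofiber of the
composite $\Sigma^{n_m}U(\cv)\to Y_m\to U(\cd_m)$. The map to $M$ extends to
$U(\cd_{m+1})$, with fiber $Y_{m+1}$ the cofiber of
$\Sigma^{n_m}U(\cv)\to Y_m$. Thus $Y_m(S)\to Y_{m+1}(S)$ is zero on $\pi_{n_m}$. It
follows that $\colim Y_m=0$, and $U(\colim\cd_m)\simeq M$.
\end{proof}

\section{The $K$-theory of the category $\A(\ct)$}
\label{S5}

\begin{notation}
\label{N5.1}
Let $\ct$ be a stable category, presented as a dg category. Let
$\cp=\tau^{\leq0}\ct$ be the dg subcategory with the same objects and with
truncated complexes of maps. It plays the role of $\ct$ with the split exact
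structure. The derived category of $\cp$-modules has a standard
$t$-structure, whose heart is the category of $H^0\ct$-modules. Let $\A(\ct)$
be the full subcategory of the $\cp$-modules with bounded, finitely presented
cohomology.
\end{notation}

The next lemma is Neeman's \cite[Lemma~1.2 and Proposition~3.3]{Neeman21}, in
the version for stable categories of \cite[Section~4]{RSW24}. We recall the
proof.

\begin{lemma}
\label{L5.2}
The category $\A(\ct)$ is a $t$-category, and there is an exact sequence
$\A(\ct)\to\Perf(\cp)\to\ct$.
\end{lemma}

\begin{proof}
The category $H^0\ct$ has weak kernels. Hence its finitely presented modules
are closed under kernels, cokernels and extensions, and $\A(\ct)$ is a
$t$-category. Write $h_y=\cp(-,y)$. A finitely presented module $C$ is the
cokernel of $H^0h_y\to H^0h_z$ for some triangle $x\to y\to z$ in $\ct$. If $W$
is the fiber of $h_y\to h_z$, then $\tau^{\leq0}W\simeq h_x$ and
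$\tau^{\geq1}W\simeq\Sigma^{-1}C$. Therefore $C$ is perfect, and it is killed by
$\Perf(\cp)\to\ct$. The same follows for every object of $\A(\ct)$.

By adjunction the $\cp$-module $Z=\ct(-,y)$ is right orthogonal to $\A(\ct)$.
The cone of $h_y\to Z$ is $\tau^{\geq1}Z$. Its cohomology modules are the
representable $H^0\ct$-modules $H^0h_{\Sigma^ny}$ with $n\geq1$, so it lies in
$\Ind\A(\ct)$. Hence the complex of maps from $h_x$ to $h_y$ in
$\Perf(\cp)/\A(\ct)$ is $Z(x)=\ct(x,y)$.
\end{proof}

To make use of the lemma we need the whole spectrum $\KK(\cp)$. When $\ct$ is
semiprimary its negative homotopy groups vanish, but a priori the radical of
$\ct$ contributes in positive degrees. We will show that it does not, provided
$U(\ct)$ is separable. The test will be to tensor with free algebras.

\begin{lemma}
\label{L5.3}
Let $B$ be a free associative algebra on $n<\infty$ generators. For a stable
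category $\cc$, let $\wK_B(\cc)$ be the cofiber of
$\KK(\cc)\to\KK(\cc\otimes B)$.
\be
\item
If $\cc$ is a $t$-category then $\pi_j\wK_B(\cc)=0$ for $j\geq1$.
\item
If $U(\cc)$ is separable then $\wK_B(\cc)=0$.
\ee
\end{lemma}

\begin{proof}
Apply Construction~\ref{C2.2} to the $t$-category $\Perf(k)$, with a single
index, $D=k$ and $E=k^{n+1}$. Let $p:E\to k$ be a coordinate, put $N=N(p)$,
and let $\cn$ be the thick subcategory generated by $N$. The generators
$\Sigma^{-1}L$ and $\iota k$ identify $\cg$ with the perfect complexes over the
quiver with two vertices and $n+1$ parallel arrows, and $N$ is the cone of one
arrow. The path algebra is hereditary, and inverting the arrow turns it into
the $2\times2$ matrices over $B$. By Neeman and Ranicki~\cite{NR04} we have
$\cg/\cn\simeq\Perf(B)$, with $\iota k$ going to $B$.

The objects $N$ and $\iota k$ give an equivalence
$U(k)\oplus U(k)\simeq U(\cg)$. Hence the cofiber of $U(k)\to U(B)$ is the
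suspension of the cofiber of $[N]:U(k)\to U(\cn)$. Tensoring with $U(\cc)$, we
find that $\wK_B(\cc)$ is the suspension of the cofiber of
\[
\KK(\cc)\la\KK(\cc\otimes\cn),
\]
the map induced by $x\mapsto x\otimes N$. If $\cc$ is a $t$-category then this
functor is unipotent. The reason is that
\[
\RHom(x\otimes N,y\otimes N)\simeq\RHom(x,y)\otimes\RHom(N,N),
\]
and $\RHom(N,N)$ has cohomology only in degrees $\geq0$, with $H^0=k$. Now
Reminder~\ref{R1.5} gives (i). It also gives $\wK_B(S)=0$ for $S$ separable.
Since $\wK_B$ factors through a colimit-preserving functor on $\Mot(k)$, we
deduce (ii).
\end{proof}

\begin{lemma}
\label{L5.4}
Let $\Gamma$ be a dg algebra concentrated in degrees $\leq0$, and let
$\ov\Gamma$ be the quotient of $H^0\Gamma$ by a nilpotent ideal. For an ordinary
algebra $B$, let $J_\Gamma(B)$ be the fiber of
$\KK(\Gamma\otimes B)\to\KK(\ov\Gamma\otimes B)$. Let $B_\bullet$ be the simplicial
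algebra
\[
B_n=k\langle x_0,\dots,x_n\rangle/(x_0+\cdots+x_n-1),
\]
where $\theta:[m]\to[n]$ acts by $x_i\mapsto\sum_{\theta(j)=i}x_j$. Then
\be
\item
$\pi_jJ_\Gamma(B)=0$ for $j\leq0$;
\item
the geometric realization $|J_\Gamma(B_\bullet)|$ is zero.
\ee
\end{lemma}

\begin{proof}
A map of connective ring spectra, which on $\pi_0$ is surjective with nilpotent
kernel, induces an isomorphism on $\KK_j$ for $j\leq0$ and a surjection on
$\KK_1$. See \cite[Lemma~2.4 and the proof of Corollary~3.5]{LT19}. This is
(i).

The idea for (ii), of computing $K$-theory from general linear groups over a
contractible simplicial ring, is due to Gersten~\cite{Gersten71}. The two face
maps $B_1\to B_0=k$ take $x_0$ to $0$ and to $1$. Hence $1=0$ in the graded ring
$\pi_*B_\bullet$, and $B_\bullet$ is contractible.

For a connective ring spectrum $\Gamma'$, let $K^{\mathrm{fr}}(\Gamma')$ be the
group completion of the $E_\infty$-monoid $\coprod_{r\geq0}B\!\GL_r(\Gamma')$. It
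has $\pi_0=\zz$, and its map to $\KK(\Gamma')$ is an isomorphism on $\pi_j$ for
$j\geq1$; see \cite[Section~9]{BGT13}. In view of (i), the spectrum
$J_\Gamma(B)$ is also the fiber of
$K^{\mathrm{fr}}(\Gamma\otimes B)\to K^{\mathrm{fr}}(\ov\Gamma\otimes B)$. Group
completion commutes with geometric realization. So it suffices to prove that,
for each $r$, the map
\begin{equation}
\label{E5.1}
|B\!\GL_r(\Gamma\otimes B_\bullet)|\la|B\!\GL_r(\ov\Gamma\otimes B_\bullet)|
\end{equation}
is an equivalence.

Let $I$ be the kernel of $\Gamma\to\ov\Gamma$. By the nilpotence, a matrix over
$H^0\Gamma\otimes B$ is invertible whenever its image over $\ov\Gamma\otimes B$
is. Thus $\GL_r(\Gamma\otimes B)\to\GL_r(\ov\Gamma\otimes B)$ is surjective on
$\pi_0$. Its fiber $G(B)$ is identified, as a space and naturally in $B$, with
$\Omega^\infty(M_r(I)\otimes B)$, by subtracting the identity matrix. The
functor $\Omega^\infty$ commutes with realizations of connective spectra, so
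$|G(B_\bullet)|$ is contractible. Hence so is $|BG(B_\bullet)|$. Realization
preserves fiber sequences whose bases are levelwise connected, and therefore
$|BG(B_\bullet)|$ is the fiber of \eqref{E5.1}. Since the target of
\eqref{E5.1} is connected, the map is an equivalence.
\end{proof}

\begin{prop}
\label{P5.5}
Assume that $k$ is perfect. Let $\ct$ be a semiprimary stable category whose
motive is separable, and let $\cp$ be as in Notation~\ref{N5.1}. Then
\[
\uK(\cp)\simeq\bigoplus_tU(D_t),
\]
where $t$ runs over the isomorphism classes of indecomposable objects of $\ct$.
\end{prop}

\begin{proof}
Let $\ov\cp$ be the quotient of $H^0\ct$ by its radical. Then
$\Perf(\ov\cp)\simeq\bigoplus_t\Perf(D_t)$, and the $D_t$ are separable because
$k$ is perfect. Fix a separable algebra $S$. For an algebra $B$, let $J(B)$ be
the fiber of
\[
\KK(\cp\otimes S\otimes B)\la\KK(\ov\cp\otimes S\otimes B).
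\]
We need to prove that $J(k)=0$.

The functor $J$ is the filtered colimit of the analogous functors for the full
subcategories of $\cp$ on finitely many indecomposables. Each of these is a
functor $J_\Gamma$ as in Lemma~\ref{L5.4}, with $\Gamma=\cp(t,t)\otimes S$ and $t$
the sum of the indecomposables in question. Consequently $\pi_jJ(B)=0$ for
$j\leq0$, and $|J(B_\bullet)|=0$.

Let $C_n$ be the cofiber of $J(k)\to J(B_n)$. By the above, $\pi_jC_n=0$ for
$j\leq0$. On the other hand $B_n$ is free on $n$ generators. By
Lemma~\ref{L5.3}(ii) the functor $\wK_{B_n}$ vanishes on $\ov\cp\otimes S$ and on
$\ct\otimes S$. Together with Lemma~\ref{L5.2} this gives
\[
C_n\simeq\wK_{B_n}(\cp\otimes S)\simeq\wK_{B_n}\big(\A(\ct)\otimes S\big).
\]
As $\A(\ct)\otimes S$ is a $t$-category, Lemma~\ref{L5.3}(i) says that
$\pi_jC_n=0$ for $j\geq1$. Hence $C_n=0$ for every $n$. The simplicial spectrum
$J(B_\bullet)$ is therefore constant, and $J(k)\simeq|J(B_\bullet)|=0$.
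\end{proof}

\section{The realization theorem}
\label{S6}

\begin{theorem}
\label{T6.1}
Let $k$ be a perfect field, and let $M$ be a separable motive over $k$. The
following are equivalent.
\be
\item
$\pi_{-1}M(S)=0$ for every separable $k$-algebra $S$.
\item
$M\simeq\uK(\cc)$ for some $k$-linear stable category $\cc$ with a bounded
$t$-structure.
\item
$M\simeq\uK(\ca)$ for some small $k$-linear abelian category $\ca$.
\item
$M\simeq\uK(R)$ for some simple, unital, von Neumann regular $k$-algebra $R$.
\ee
\end{theorem}

\begin{proof}
For (iv)$\Rightarrow$(iii) take the finitely generated projective $R$-modules,
and for (iii)$\Rightarrow$(ii) take $\mathbf{D}^b(\ca)$. The implication
(ii)$\Rightarrow$(i) follows from Lemma~\ref{L1.6}(i) and
Reminder~\ref{R1.5}(i).

Assume (i). By Lemma~\ref{L4.3} there is a stable category $\cd$ with
$U(\cd)\simeq\Sigma^2M$. By Lemma~\ref{L4.2} there is a semiprimary $\ct$ with
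$U(\ct)\simeq F\oplus\Sigma M$, where $F$ is a nonempty coproduct of copies of
$U(k)$. This motive is separable. Hence Lemma~\ref{L5.2} and
Proposition~\ref{P5.5} give a fiber sequence
\[
\uK\big(\A(\ct)\big)\la F'\xrightarrow{\ (\alpha,\beta)\ }F\oplus\Sigma M,
\qquad\text{where }F'=\uK(\cp)\simeq\bigoplus_tU(D_t).
\]
The components of $\beta$ lie in the groups $\pi_{-1}M(D_t)$, so $\beta$ is null.
The map $K_0(\cp)\to K_0(\ct)$ is surjective, since $\cp$ and $\ct$ have the same
objects. Thus $\pi_0F'(k)\to\pi_0F(k)$ is surjective. As $F$ is a coproduct of
copies of $U(k)$, the map $\alpha$ has a section. Writing $F''$ for the fiber of
$\alpha$, we conclude that
\[
\uK\big(\A(\ct)\big)\simeq M\oplus F''\qquad\text{and}\qquad F''\oplus F\simeq F'.
\]

Let $\cc_1$ be the direct sum of $\A(\ct)$ and one copy of $\Perf(k)$ for each
summand of $F$. This is a nonzero $t$-category with
$\uK(\cc_1)\simeq M\oplus F'$. Apply Lemma~\ref{L3.1} to the inclusion of the
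summand $F'$. It gives a nonzero $t$-category $\cc_2$ with $\uK(\cc_2)\simeq M$.
Now Theorem~\ref{T3.3} gives (iv).
\end{proof}

\begin{corollary}
\label{C6.2}
Let $k$ be an algebraically closed field and let $X$ be a $\KK(k)$-module. The
following are equivalent.
\be
\item
$\pi_{-1}X=0$.
\item
$X\simeq\KK(\cc)$ for some $k$-linear stable category $\cc$ with a bounded
$t$-structure.
\item
$X\simeq\KK(\ca)$ for some small $k$-linear abelian category $\ca$.
\item
$X\simeq\KK(R)$ for some simple, unital, von Neumann regular $k$-algebra $R$.
\ee
The equivalences in \textup{(ii)--(iv)} are of $\KK(k)$-modules.
\end{corollary}

\begin{proof}
By Remark~\ref{R1.4} we have $X=M(k)$ for a unique separable motive $M$, and
each $M(S)$ is a finite sum of copies of $X$. Apply Theorem~\ref{T6.1}.
\end{proof}

\begin{corollary}
\label{C6.3}
Let $k$ be any field, and let $\{G_n\}_{n\in\zz}$ be abelian groups. There is a
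small $k$-linear abelian category $\ca$ with $\KK_n(\ca)\cong G_n$ for all $n$
if and only if $G_{-1}=0$. In this case $\ca$ may be taken to be the category
of finitely generated projective modules over a simple von Neumann regular
$k$-algebra.
\end{corollary}

\begin{proof}
The necessity is Schlichting's theorem. For the sufficiency we may replace $k$
by its algebraic closure. The ring spectrum $\KK(k)$ is connective with
$\pi_0=\zz$, so it maps to the Eilenberg--MacLane spectrum $H\zz$. This makes
$X=\bigoplus_n\Sigma^nHG_n$ a $\KK(k)$-module, and Corollary~\ref{C6.2} applies.
\end{proof}

\begin{example}
\label{E6.4}
The spectra that occur need not be sums of Eilenberg--MacLane spectra. The
periodic complex $K$-theory spectrum $KU$ is an algebra over
$\KK(\mathbb{C})$, and $\pi_{-1}KU=0$. So there is a simple von Neumann regular
$\mathbb{C}$-algebra $R$ with $\KK(R)\simeq KU$.
\end{example}

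We end by showing that Corollary~\ref{C6.2} does not extend to all perfect
fields. Thus the algebras $S\neq k$ cannot be omitted from
Theorem~\ref{T6.1}(i).

\begin{example}
\label{E6.5}
Let $k=\qq(t)$ and $L=\qq(i)(t)$, with $i^2=-1$. We use the localization
sequence for the affine line, and Borel's computation of the ranks of the
$K$-groups of number fields; see \cite[Chapters~IV and~V]{Weibel13}. The group
$K_3(k)$ is torsion, because $K_3(\qq)$ is torsion and so is $K_2$ of every
number field. The group $K_3(\qq(i))$ has an element $a$ of infinite order. Put
$b=t-i\in K_1(L)$, and let
\[
c=\tr_{L/k}(ab)\in K_4(k).
\]
The residue of $ab$ is $\pm a$ at the point $t=i$ and is zero at $t=-i$. Transfer
commutes with residues. So the residue of $c$ at the closed point $t^2+1=0$ is
$\pm a$, and $c$ has infinite order.

Consider the $\KK(k)$-module $X=\Sigma^{-4}\KK(k)\otimes\qq$. We have
$\pi_{-1}X=K_3(k)\otimes\qq=0$, and multiplication by $c$ is nonzero on
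$\pi_{-4}X$. Now let $\cc$ be any $t$-category over $k$, and let
$x\in\KK_{-4}(\cc)$ have image $x_L$ in $\KK_{-4}(\cc\otimes L)$. The projection
formula gives
\[
x\cdot c=\tr_{L/k}\big((x_L\cdot a)\cdot b\big)=0,
\]
because $x_L\cdot a$ lies in $\KK_{-1}(\cc\otimes L)=0$. Therefore $X$ is not
equivalent, as a $\KK(k)$-module, to the $K$-theory of any $k$-linear category
with a bounded $t$-structure.
\end{example}

\end{document}
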